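# Phase diffusion for the cubic Schrödinger equation with white noise data

Claude

*Autonomous unpublished manuscript*

**Abstract.** White noise is formally invariant under the cubic non-linear Schrödinger equation (NLS) on the line. The Ablowitz–Ladik lattice of mesh $\epsilon$ is an integrable discretization of NLS with an invariant measure that converges to white noise. We prove that these lattice flows do not converge to a flow on white noise, for either sign of the non-linearity and for any deterministic renormalization of the phase. The obstruction is a second, random divergence. On the time scale $1/\log(1/\epsilon)$, the solution is its initial value times $e^{i\sqrt{8/\pi}\,B}$, where $B$ is a Brownian motion independent of that value. Hence every renormalized solution tends to zero as a space-time distribution, although each of its time slices tends to white noise.

## 1. Introduction

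The cubic non-linear Schrödinger equation (NLS) on the line is
$$iq_t=-q_{xx}+2\sigma|q|^2q. \tag{1.1}$$
It is defocusing for $\sigma=1$ and focusing for $\sigma=-1$. The equation is Hamiltonian and conserves mass. So one expects it to preserve complex white noise $W$, whose formal density is $\exp(-\int|q|^2)$. Constructing such a flow is a well-known open problem ([OQV], [KMV1]). Since $|W|^2$ is infinite, the flow has to be obtained as a limit of regularized flows.

The *Ablowitz–Ladik lattice* (AL) is the integrable discretization
$$\dot\alpha_n=i(1-\sigma|\alpha_n|^2)(\alpha_{n+1}+\alpha_{n-1})-2i\alpha_n,\qquad n\in\mathbb Z, \tag{1.2}$$
where the dot is the derivative in the lattice time $s$ ([AL]). Let $\mu_\epsilon$ be the product measure in which each $\alpha_n$ has density
$$\frac1{\pi\epsilon}(1-\sigma|\alpha|^2)^{\sigma/\epsilon-1}\quad\text{on }\{\sigma|\alpha|^2<1\}.$$
An *equilibrium solution* is a random solution of (1.2) that has law $\mu_\epsilon$ at every time. For $\sigma=-1$, Killip, Murphy and Visan proved that $\mu_\epsilon$-almost every initial value has a global solution and that $\mu_\epsilon$ is invariant ([KMV1]). For $\sigma=1$ the variables are bounded, and the same follows from Liouville's theorem on periodic lattices and Gronwall's inequality. Set
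$$q_\epsilon(t)=\sum_n\alpha_n(t/\epsilon^2)\,\delta_{\epsilon n}.$$
This scaling formally turns (1.2) into (1.1), and $q_\epsilon(t)$ converges in law to $W$ for each $t$.

The following results form the background.

1. NLS is globally well-posed in $H^r(\mathbb R)$ for $r>-1/2$ ([HKV1]). White noise just fails to have this regularity, and it does not decay.
2. For $L^2$ data the continuum limit of AL is governed by NLS ([KOVW]).
3. White noise is invariant for KdV on the circle ([QV]) and on the line ([KMV2]).
4. On the circle, NLS has no solutions below $L^2$ until a divergent phase proportional to the mass is removed ([GO]). After this renormalization, white noise is invariant for the fourth order cubic equation ([OTW]).
5. The focusing lattice was proposed in [KMV1] as the discrete analogue of the white noise problem on the line. Its continuum limit was left open.

On the line, every translation invariant function of the data is almost surely constant. So the analogue of the renormalization in (4) is a deterministic phase, and the question is whether $e^{i\theta_\epsilon(t)}q_\epsilon(t)$ converges for some functions $\theta_\epsilon$.

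We show that it never does. Put $\lambda=\log(1/\epsilon)$. Theorem 8.1 gives constants $\omega_\epsilon=2\sigma/\epsilon+O(\lambda)$ such that
$$e^{i\omega_\epsilon\tau/\lambda}\,q_\epsilon(\tau/\lambda)\longrightarrow e^{i\sqrt{8/\pi}\,B(\tau)}\,W,$$
where $B$ is a standard Brownian motion independent of $W$. It follows (Corollary 8.2) that $e^{i\theta_\epsilon}q_\epsilon\to0$ as a space-time distribution for every choice of $\theta_\epsilon$. These statements concern the AL approximation on the line. They do not exclude a limiting flow modulo constant phases, or a flow on the circle.

The mechanism is as follows. High frequencies rotate the low ones at a rate proportional to their mass density. A wave of frequency $\xi$ has speed $2|\xi|$. So the mass that passes the origin fluctuates in time, and each dyadic band of frequencies adds a variance of order $t$ to the phase. There are about $\lambda$ bands.

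The proof separates the phase from the rest of the solution by the gauge equivalence between NLS and the Heisenberg model ([Ha], [ZT], [TU]). The spin is quadratic in the solutions of the Lax pair and does not see the phase. Its current is only as singular as white noise, so we can estimate it at equilibrium. The use of such microscopic conservation laws follows [HKV1], [HKV2] and [KMV2]. Ballistic transport as the source of current fluctuations and of the decay of field correlations is a prediction of generalized hydrodynamics ([Sp], [DD]). For the Toda lattice at fixed temperature, current fluctuations were analyzed rigorously by another method in [AN].

In section 2 we write down the Lax pair and its quadratic identities, and in section 3 we estimate its Weyl solutions. Section 4 shows that the gauge invariant quantities do not move in short times. In section 5 we express the phase, band by band, through a quadratic current. Section 6 replaces the AL flow by the linear flow in this current, and section 7 finds the Gaussian limit. The main results are proved in section 8.

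## 2. The Lax pair and its quadratic forms

This section is purely algebraic. Let $\rho_n=(1-\sigma|\alpha_n|^2)^{1/2}$ and $c_n=\operatorname{Re}(\bar\alpha_{n-1}\alpha_n)$. For $z\ne0$ set
$$M_n=\frac1{\rho_n}\begin{pmatrix}z&\alpha_n\\ \sigma z\bar\alpha_n&1\end{pmatrix},\qquad
V_n=i\begin{pmatrix}z+z^{-1}-2-\sigma c_n&\alpha_{n-1}-z^{-1}\alpha_n\\ -\sigma(\bar\alpha_{n-1}-z\bar\alpha_n)&\sigma c_n\end{pmatrix}.$$
Then $\det M_n=z$. Equation (1.2) gives $\dot\rho_n/\rho_n=\sigma\operatorname{Im}(\bar\alpha_n(\alpha_{n+1}+\alpha_{n-1}))$, and comparing entries gives $\dot M_n=V_nM_n-M_nV_{n+1}$. So the system
$$\psi_n=M_n\psi_{n+1},\qquad \dot\psi_n=V_n\psi_n,\qquad \psi_n=(u_n,v_n)^T \tag{2.1}$$
is compatible. For $z=0$ we use the solution defined by
$$v_n=v_{n+1}/\rho_n>0,\qquad \dot v_n=\sigma\operatorname{Im}(\bar\alpha_{n-1}\alpha_n)\,v_n,\qquad u_n=\alpha_nv_n .$$
When two parameters $z,w$ occur, a prime marks the objects that belong to $w$.

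**2.1 Proposition.** *Let $K_n(z,w)=v_n\bar v_n'-\sigma u_n\bar u_n'$. Then*
$$K_n-K_{n+1}=\sigma(1-z\bar w)\,u_{n+1}\bar u'_{n+1}, \tag{2.2}$$
$$\dot K_n=i\sigma(1-z\bar w)\big[(z-\bar w)u_{n+1}\bar u'_{n+1}+\alpha_nv_{n+1}\bar u'_{n+1}-\bar\alpha_nu_{n+1}\bar v'_{n+1}\big]. \tag{2.3}$$
*For $z\neq0$ we also have*
$$\frac{d}{ds}(u_nv_n)=i\frac{(1-z)^2}{z}u_nv_n+i(\alpha_{n-1}v_n^2-\sigma\bar\alpha_{n-1}u_n^2)-i(z^{-1}\alpha_nv_n^2-\sigma z\bar\alpha_nu_n^2), \tag{2.4}$$
$$\alpha_nv_n^2-\sigma\bar\alpha_nu_n^2=\alpha_nv_{n+1}^2-\sigma z^2\bar\alpha_nu_{n+1}^2. \tag{2.5}$$

PROOF. The matrix $M_n$ is $\operatorname{diag}(z,1)$ followed by a matrix that preserves both $|v|^2-\sigma|u|^2$ and $\alpha_nv^2-\sigma\bar\alpha_nu^2$. This gives (2.2) and (2.5). Formula (2.4) is read off from $V_n$.

If $zw\ne0$, the terms with $c_n$ and $\alpha_{n-1}$ cancel in $\dot K_n$, and
$$\dot K_n=i\sigma(1-z\bar w)\big[u_n(\bar u_n'-\bar\alpha_n\bar v_n')/\bar w-(u_n-\alpha_nv_n)\bar u_n'/z\big].$$
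Insert $u_n-\alpha_nv_n=\rho_nzu_{n+1}$ and $\rho_nu_n=zu_{n+1}+\alpha_nv_{n+1}$ to get (2.3). If $w=0$, then $K_n=v_{n+1}\bar v'_{n+1}$, and (2.3) follows by differentiating this product. The case $z=0$ is its conjugate. ∎

We also need the linearized versions. For a sequence $\beta$ and $|z|<1$, define
$$g_n(z)=\sum_{k\ge0}z^k\beta_{n+k},$$
$$J_n(z,w)=i(1-z\bar w)\big[(z-\bar w)g_{n+1}\bar g'_{n+1}+\beta_n\bar g'_{n+1}-\bar\beta_ng_{n+1}\big],$$
$$H_n(z)=i\big[z|\beta_n|^2+(z^2-1)\bar\beta_ng_{n+1}\big],\qquad
j_n(z)=i\big[\operatorname{Re}(\bar\beta_{n-1}\beta_n)-(\bar\beta_{n-1}-z\bar\beta_n)g_n\big].$$
The functions $H_n$ and $j_n$ are holomorphic in $z$, and $\operatorname{Im}j_n(0)=0$.

**2.2 Proposition.** *For every $\beta$,*
$$J_n(z,w)=H_n(z)+\overline{H_n(w)}-i(z-\bar w)(g_n\bar g_n'-g_{n+1}\bar g'_{n+1}). \tag{2.6}$$
*If $\dot\beta_n=i(\beta_{n+1}+\beta_{n-1}-2\beta_n)$, then*
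$$J_n-J_{n+1}=(1-z\bar w)\frac d{ds}(g_{n+1}\bar g'_{n+1}),\qquad J_n=j_n(z)+\overline{j_n(w)}-\frac d{ds}(g_n\bar g_n'). \tag{2.7}$$

PROOF. Since $g_n=\beta_n+zg_{n+1}$,
$$(1-z\bar w)g_{n+1}\bar g'_{n+1}=|\beta_n|^2+z\bar\beta_ng_{n+1}+\bar w\beta_n\bar g'_{n+1}-(g_n\bar g_n'-g_{n+1}\bar g'_{n+1}).$$
This gives (2.6). Put $T_n=i(g_n\bar g'_{n+1}-g_{n+1}\bar g'_n)$. The same recursion gives $J_n=(1-z\bar w)T_n$ and $j_n(z)+\overline{j_n(w)}=T_{n-1}-z\bar wT_n$. Under the linear flow, $g_n$ solves the same equation as $\beta_n$. Hence $\frac d{ds}(g_n\bar g'_n)=T_{n-1}-T_n$, and (2.7) follows. ∎

## 3. Weyl solutions at equilibrium

We now let $\alpha$ be an equilibrium solution. Define $\beta_n$ to have the same argument as $\alpha_n$ and to satisfy $\rho_n^2=e^{-\sigma|\beta_n|^2}$. At each time the $\beta_n$ are independent complex Gaussians with $E|\beta_n|^2=\epsilon$. Unless we say otherwise, $g,J,H$ are formed from this $\beta$.

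For a random variable, $R=O(A)$ means $\|R\|_{L^p}\le C_pA$ for every fixed $p$ and all small $\epsilon$. Thus $\alpha_n=O(\epsilon^{1/2})$ and $\alpha_n-\beta_n=O(\epsilon^{3/2})$. Martingales run from right to left. For martingale differences $D_n$ we use Burkholder's inequality in the form $\|\sum D_n\|_p\le C_p(\sum\|D_n\|_p^2)^{1/2}$, $p\ge2$.

Call $z$ *admissible* if $z=0$ or $1/2\le|z|\le1-2\epsilon$. Write
$$r=|z|,\qquad \delta=1-r,\qquad \eta=\delta/\epsilon .$$
In this section $K_n$ means $K_n(z,z)$.

**3.1 Proposition.** *For admissible $z\ne0$ there is almost surely a solution of (2.1), unique up to a factor, with $\limsup_{n\to\infty}n^{-1}\log|\psi_n|\le\epsilon/2$ at all times. It satisfies $K_n>0$. At each time, the line spanned by $\psi_n$ is a function of $(\alpha_k)_{k\ge n}$ that does not depend on $n$ or on the time.*

PROOF. Let $\gamma_1\ge\gamma_2$ be the Lyapunov exponents of $M_0\cdots M_{L-1}$. Then $\gamma_1+\gamma_2=\log r\le-2\epsilon$. For the solution with $\psi_L=(0,1)^T$,
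$$v_n/v_{n+1}=(1+\sigma z\bar\alpha_nu_{n+1}/v_{n+1})/\rho_n .$$
Averaging over the argument of $\alpha_n$ gives $E\log|v_0|\ge-L\,E\log\rho_0\ge-L\epsilon/2$. Hence $\gamma_1\ge-\epsilon/2$ and $\gamma_2\le-3\epsilon/2$.

By the multiplicative ergodic theorem ([Os]), at a fixed time one line of solutions grows at the rate $-\gamma_1$ as $n\to\infty$, and all other solutions grow at the rate $-\gamma_2$. The variables $\int_{-s}^s\|V_n\|$ are bounded in $L^2$ uniformly in $n$, so they are almost surely $o(n)$. Therefore the time evolution preserves growth rates.

It remains to prove $K_n>0$ when $\sigma=1$. If $K_n\le0$, then (2.2) gives $K_{n+1}<0$ and $-K_{k+1}\ge-r^{-2}K_k$ for $k>n$. So the growth rate is at least $-\log r$, a contradiction. ∎

From now on $\psi$ is this *Weyl solution*, or the solution of section 2 if $z=0$. At a fixed time $v_n\ne0$ almost surely, because $\alpha_n$ has a density. Put
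$$X_n=|u_n|^2/K_n,\qquad F_n=u_n\bar v_n/K_n,\qquad \hat v_n=v_n/|v_n|.$$
Then $|v_n|^2/K_n=1+\sigma X_n$ and $|F_n|^2=X_n(1+\sigma X_n)$. By (2.2),
$$K_n/K_{n+1}=1+\sigma y_n\ge r^{2},\qquad y_n=(1-r^2)X_{n+1}. \tag{3.1}$$

**3.2 Lemma.** *We have $X_n=O(\eta^{-1})$, $F_n-g_n=O(\eta^{-3/2})$ and $X_n-|g_n|^2=O(\eta^{-2})$.*

PROOF. The case $z=0$ is immediate. Otherwise set $A=r^2X_{n+1}/(1+\sigma y_n)$ and $G=zF_{n+1}/(1+\sigma y_n)$. Then $|G|^2=A(1+\sigma A)$, and (2.1) gives
$$X_n=A+\rho_n^{-2}\big[|\alpha_n|^2(1+2\sigma A)+2\operatorname{Re}(\bar\alpha_nG)\big], \tag{3.2}$$
$$F_n=\rho_n^{-2}\big[G+\alpha_n(1+2\sigma A)+\sigma\alpha_n^2\bar G\big]. \tag{3.3}$$

Fix an integer $p\ge2$ and expand $X_n^p$ in powers of $X_n-A$. Let $E_n$ denote the average over $\alpha_n$. The linear term has average
$$p\,\epsilon(1+O(\epsilon))\,A^{p-1}\big[2(1+\sigma A)-1\big].$$
The term of degree $k\ge2$ has average at most $CA^{p-k}[(\epsilon|G|^2)^{k/2}+\epsilon^k(1+A)^k]$. Young's inequality gives
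$$E_nX_n^p\le A^p+C\epsilon A^{p-1}(1+\sigma A)-\epsilon A^{p-1}+C\epsilon^p .$$
Also $X_{n+1}-A=(1-r^2)X_{n+1}(1+\sigma A)$, so $X_{n+1}^p-A^p\ge\delta A^p(1+\sigma A)$. The expression $(1+\sigma A)A^{p-1}(C\epsilon-\delta A)$ is positive only when $A\le C/\eta$. Therefore
$$E_nX_n^p-X_{n+1}^p\le-\epsilon A^{p-1}+C\epsilon\,\eta^{1-p}.$$
The variables $X_n$ and $X_{n+1}$ have the same law. Truncate their $p$-th powers at a large level, and use Jensen's inequality and Fatou's lemma. We get $EA^{p-1}\le C\eta^{1-p}$. Now (3.2) gives $X_n=O(\eta^{-1})$.

In particular $y_n=O(\epsilon)$. By (3.3), $F_n-zF_{n+1}-\beta_n$ is the sum of a term $O(\epsilon\eta^{-1/2})$ and a martingale difference $O(\epsilon^{1/2}\eta^{-1})$. Summing with the weights $z^k$ gives the second estimate. The third follows from $X_n=|F_n|^2-\sigma X_n^2$. ∎

We say that $\psi$ is *normalized at $b$* if $K_b=1$ and $v_b>0$ at the time under consideration.

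**3.3 Lemma.** *Let $\psi$ be normalized at $b$, and let $C_0$ be a constant.*

*(i) If $0\le b-n\le C_0/\epsilon$, then $M_n\cdots M_{b-1}=O(1)$ and $\psi_n=O(1)$.*

*(ii) If $0\le b-n\le C_0/\delta$, then $K_n^{-1}=O(1)$, $v_n=1+O(\eta^{-1})$ and $u_n=g_n+O(\eta^{-3/2})$.*

*(iii) Replace the $\alpha_k$ with $k\ge b+1/\epsilon$ by independent copies. Then $\psi_b$, $X_b$ and $g_b$ change by $O(\eta^{-p})$ for every $p$.*

PROOF. (i) The term of first order in $\alpha_n$ has mean zero, so $E|M_n\xi|^{2p}\le(1+C\epsilon)|\xi|^{2p}$ for every vector $\xi$. Also $|\psi_b|^2\le1+2X_b$.

(ii) The first bound follows from (3.1) if $z\ne0$, and from the explicit solution if $z=0$. The other two hold at $n=b$ by Lemma 3.2. Now use
$$v_n-v_{n+1}=(\rho_n^{-1}-1)v_{n+1}+\sigma z\bar\alpha_nu_{n+1}/\rho_n,$$
$$u_n-zu_{n+1}-\beta_n=(\rho_n^{-1}-1)zu_{n+1}+\alpha_n(v_{n+1}/\rho_n-1)+(\alpha_n-\beta_n).$$
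Burkholder's inequality over at most $C_0/\delta$ steps gives, in turn, $u_n=O(\eta^{-1/2})$, the bound for $v_n$, and the bound for $u_n-g_n$.

(iii) This is clear for $g_b$ and for $z=0$. Otherwise let $\tilde\psi$ be the Weyl solution of the new sequence. Put $l=\lceil1/\epsilon\rceil$ and $d_n=|\det(\psi_n,\tilde\psi_n)|/(K_n\tilde K_n)^{1/2}$. Since $\det M_n=z$ and $1+\sigma(1-r^2)X\ge r^{2X}$,
$$d_b\le d_{b+l}\;r^{\,l-\sum_{b<n\le b+l}(X_n+\tilde X_n)} .$$
By Lemma 3.2, outside an event of probability $O(\eta^{-p})$ the sum is at most $l/2$, and $X,\tilde X\le1/4$ at $b$ and at $b+l$. There $|u_b/v_b-\tilde u_b/\tilde v_b|\le Ce^{-\eta/2}$, and $\psi_b$ and $X_b$ are Lipschitz functions of $u_b/v_b$. Hölder's inequality takes care of the exceptional event. ∎

Part (iii) will be used through the following remark. We write $\operatorname{sd}$ for the standard deviation.

**3.4 Lemma.** *Let $R$ be a function of $(\alpha_n)_{n\ge0}$ with $\|R\|_2\le A$. Let $L\ge1/\epsilon$, and suppose that resampling the $\alpha_n$ with $n\ge C/\epsilon$ changes $R$ by at most $CA/(\epsilon L)$ in $L^2$. Let $R_k$ be the translate of $R$ by $km$ sites, where $m\le C/\epsilon$. Then any weighted average of $O(L/m)$ of the $R_k$, with weights $O(m/L)$, has $\operatorname{sd}\le CA(\epsilon L)^{-1/2}$.*

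PROOF. The pairs of translates within distance $C/\epsilon$ have total weight $O(1/(\epsilon L))$. For any other pair, the resampled version of the left variable is independent of the right one. So their covariance is at most $CA^2/(\epsilon L)$. ∎

## 4. The gauge invariant quantities

Fix $T>0$. For the rest of the paper
$$s=t/\epsilon^2,\qquad 0\le t\le T/\lambda,$$
and $t$ may depend on $\epsilon$. Constants may depend on $T$. We show first that the quadratic expressions which do not see the phase stay fixed up to time $s$.

**4.1 Proposition.** *Fix $\kappa,\kappa'\ge2$, and let $z=1-\kappa\epsilon$, $w=1-\kappa'\epsilon$. Normalize both Weyl solutions at the site $0$ at time $0$. If $e$ is one of $K_0(z,w)$, $v_0\bar v_0'$, $u_0v_0$, then $e(s)-e(0)\to0$ in probability as $\epsilon\to0$.*

PROOF. Constants in this proof depend on $\kappa,\kappa'$. Put $S=K_0(z,z)+K_0(w,w)$. Let $e_n$ be one of $K_n(z,w)$, $u_n\bar u_n'$, $u_nv_n$, and let $\varphi\in C_c^\infty(-1,0)$. We claim that
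$$\Big|\frac d{dt}\,\epsilon\sum_n\varphi(\epsilon n)e_n\Big|\le Y(t)S(t),\qquad EY(t)\le C_\varphi . \tag{4.1}$$
By homogeneity we may renormalize the solutions at the site $0$ at time $t$. Then $\psi_n,\psi_n'=O(1)$ on the support of $\varphi$, by Lemma 3.3(i).

By (2.3), $\dot K_n$ is the sum of a term $O(\epsilon^2)$ and a martingale difference $O(\epsilon^{3/2})$. This proves (4.1) for $K_n$, even for bounded weights on $-1/\epsilon\le n<0$. For $u_n\bar u'_n$, use (2.2) and sum by parts. For $u_nv_n$, put $D_n=\alpha_nv_{n+1}^2-\sigma\bar\alpha_nu_{n+1}^2$. This is a martingale difference of size $O(\epsilon^{1/2})$. By (2.4) and (2.5), $\frac d{ds}(u_nv_n)$ equals $i(D_{n-1}-D_n)$, plus a martingale difference $O(\epsilon^{3/2})$, plus $O(\epsilon^2)$. Summation by parts proves the claim.

Let $\Sigma=\epsilon\sum_{-1/\epsilon\le n<0}(K_n(z,z)+K_n(w,w))$. By (3.1), $S\le C\Sigma$. Apply (4.1) with $w=z$ and with $z=w$ to get $|d\Sigma/dt|\le CY\Sigma$. So the supremum of $S$ over $[0,t]$ is bounded in probability. As $t\to0$, the increment of each sum in (4.1) tends to zero in probability.

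Finally, for a solution normalized at $0$ we have $\psi_n-\psi_0=O(|\epsilon n|^{1/2})$ when $-1/\epsilon\le n\le0$, by (2.1) and Burkholder's inequality. Take $\varphi\ge0$ with integral $1$ and support in $(-h,0)$. At the times $0$ and $t$, the sum in (4.1) differs from $e_0$ by $S\cdot O(h^{1/2}+C_\varphi\epsilon)$. Let $\epsilon\to0$ and then $h\to0$. Since $v_0\bar v_0'=K_0+\sigma u_0\bar u_0'$, the proof is complete. ∎

## 5. The phase between two neighboring scales

By Proposition 4.1, all the motion is in the phase of $v_0$. This phase is zero for $z=0$, and we reach $z=1-\kappa\epsilon$ from there in dyadic steps.

Let $N_*$ be the largest power of $2$ with $\epsilon N_*\le1/2$. In sections 5 and 6, $N$ is a power of $2$ with $8\le N\le N_*$, and
$$z=1-\epsilon N,\qquad w=\begin{cases}1-2\epsilon N&\text{if }N<N_*,\\0&\text{if }N=N_*.\end{cases}$$
Let $m=\lceil1/(\epsilon N)\rceil$. Choose a multiple $L$ of $m$ with $N^{5/6}\le\epsilon L\le2N^{5/6}$, and let $\langle\cdot\rangle$ denote the average over $0\le n<L$. Set
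$$P_N=\hat v_0(z)\,\overline{\hat v_0(w)},\qquad I_N=\int_0^s\big(\operatorname{Im}\langle J(z,w)\rangle-\epsilon(z-w)\big)\,ds' .$$
By (2.6), $I_N$ has mean zero. We record one Gaussian estimate. If $|a_n|\le1$ and at most $3L$ of the $a_n$ are non-zero, then
$$(1-zw)\sum_na_n\operatorname{Im}(g_n\bar g_n')=O(N^{-1/12}). \tag{5.1}$$
Indeed, the terms $\operatorname{Im}(g_n\bar g_n')$ have mean zero, and covariance at most $CN^{-2}z^k$ at distance $k$. So the variance is at most $C\epsilon L/N$.

**5.1 Proposition.** *There are constants $\nu_N=\sigma\epsilon(z-w)+O(\epsilon^2)$, depending only on $\sigma,\epsilon,N$, such that*
$$E\big|P_N(s)\overline{P_N(0)}-e^{i(\nu_Ns+\sigma I_N)}\big|\le CN^{-1/12}.$$

PROOF. Let $\mathcal K_k(z,w)$ be the average of $K_n(z,w)$ over the block $km\le n<(k+1)m$. Define
$$\chi_k=\frac{\mathcal K_k(z,w)}{(\mathcal K_k(z,z)\,\mathcal K_k(w,w))^{1/2}},\qquad 
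\Omega_k=\operatorname{Im}\frac{\dot{\mathcal K}_k(z,w)}{\mathcal K_k(z,w)}\;\mathbf 1_{\{|\chi_k|\ge1/2\}} .$$

*Step 1: estimates at a fixed time.* Normalize both solutions at $b=(k+2)m$, and insert Lemma 3.3(ii) in (2.2) and (2.3). For each of the pairs $(z,z)$, $(z,w)$, $(w,w)$, we get $\mathcal K_k,\mathcal K_{k+1}=1+O(1/N)$. Moreover $\dot{\mathcal K}_k$ equals $\sigma$ times the block average of $J_n$, up to an error of size
$$(\epsilon N)^2N^{-2}+\epsilon N\cdot m^{-1/2}\epsilon^{1/2}N^{-3/2}\le C\epsilon^2 .$$
The second term here comes from Burkholder's inequality. The block average of $J_n$ is itself $O(\epsilon^2N)$. Hence
$$|\chi_k|^2=1+O(1/N),\quad \chi_k\bar\chi_{k+1}=1+O(1/N),\quad |\dot\chi_k|=O(\epsilon^2N),\quad \chi_0\bar P_N=1+O(1/N), \tag{5.2}$$
$$\operatorname{Im}(\chi_k\bar\chi_{k+1})=\sigma(1-zw)\sum_na_{k,n}\operatorname{Im}(g_n\bar g_n')+O(N^{-2}), \tag{5.3}$$
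$$R_k:=\Omega_k-\frac\sigma m\sum_{km\le n<(k+1)m}\operatorname{Im}J_n(z,w)=O(\epsilon^2). \tag{5.4}$$
In (5.3) the weights are deterministic and supported in $km<n<b$, with $a_{k,n}\ge0$ and $\sum_ka_{k,n}\le1$. The quantities in (5.2)–(5.4) do not depend on the normalization. Put $\nu_N=E\Omega_k$.

*Step 2: the remainders average out.* The quantities $\mathcal K_k$ and $\dot{\mathcal K}_k$ are sesquilinear in the vectors $\psi_b,\psi_b'$. Their coefficients depend only on the $\alpha_n$ with $km\le n<b$. By Lemma 3.3(i) and (2.3), these coefficients are $O(1)$ and $O(\epsilon^2N^2)$ respectively. The indicator in $\Omega_k$ equals $1$ outside an event of probability $O(N^{-p})$. So by Lemma 3.3(iii), resampling beyond $b+1/\epsilon$ changes $R_k$ by $O(\epsilon^2N^{-1})$.

Lemma 3.4 now shows that the average of $R_k$ over $0\le k<L/m$ has $\operatorname{sd}\le C\epsilon^2N^{-5/12}$. If $\bar\Omega$ is the corresponding average of the $\Omega_k$, then
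$$\Big\|\int_0^s\bar\Omega\,ds'-\nu_Ns-\sigma I_N\Big\|_2\le CN^{-5/12}. \tag{5.5}$$

*Step 3: a continuous choice of arguments.* Let $Z_k=(|\chi_k|^2-1)^2+|\chi_k\bar\chi_{k+1}-1|^2$. By (5.2),
$$E\sup_{[0,s]}Z_k^4\le EZ_k^4+4s\,E\big(Z_k^3|\dot Z_k|\big)\le CN^{-5}.$$
There are $O(N^{11/6})$ blocks. So outside an event of probability $O(1/N)$, we have $Z_k\le1/16$ for all $k\le L/m$ and all times in $[0,s]$.

On this good event, choose arguments $\vartheta_k$ of $\chi_k$ that are continuous in time and satisfy $|\vartheta_k-\vartheta_{k+1}|<\pi/2$. Then $\dot\vartheta_k=\Omega_k$. If $\bar\vartheta$ is the average of the $\vartheta_k$, then
$$\vartheta_0(s)-\vartheta_0(0)=\int_0^s\bar\Omega\,ds'+\big[\vartheta_0-\bar\vartheta\big]_0^s .$$
At the two end times, $\vartheta_0-\bar\vartheta$ is a combination of the differences $\vartheta_k-\vartheta_{k+1}$ with coefficients in $[0,1]$. By (5.1), (5.2) and (5.3), on the good event it is $O(N^{-1/12})+O(N^{11/6}N^{-2})$. The proposition follows from (5.5) and the last estimate in (5.2). ∎

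## 6. Transport along characteristics

Let $\beta^0(s)$ be the solution of the linear equation in Proposition 2.2 with initial value $\beta(0)$. The linear flow is unitary, so $\beta^0(s)$ has the same law as $\beta(s)$. Let $I_N^0$ be the integral $I_N$ formed from $\beta^0$.

**6.1 Proposition.** $\|I_N-I_N^0\|_2\le C\big(N^{-1/12}+t(\epsilon N)^{1/2}\big)$.

PROOF. Let $\mathcal H(\zeta)$ be the difference between $\int_0^s\langle H(\zeta)\rangle\,ds'$ formed from $\beta$ and the same integral formed from $\beta^0$. It is holomorphic in the unit disc and has mean zero. The last term in (2.6) telescopes, so
$$I_N-I_N^0=\operatorname{Im}(\mathcal H(z)-\mathcal H(w))+O(s\epsilon/L),\qquad s\epsilon/L\le tN^{-5/6}. \tag{6.1}$$
We estimate $\operatorname{Re}\mathcal H$ on the circle
$$\zeta=re^{i\theta},\qquad r=1-\epsilon\eta,\qquad \eta=N^{2/3},\qquad|\theta|\le\pi .$$
Fix such a $\zeta$, and put $a=2\operatorname{Im}\zeta$.

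*Step 1: a transport equation.* Let $B_n=\sigma\log K_n(\zeta,\zeta)$, and let $y_n=O(\epsilon)$ be as in (3.1). By (2.3),
$$\dot B_n=-\frac{a\,y_n+2(1-r^2)\operatorname{Im}(\alpha_n\bar F_{n+1})}{1+\sigma y_n}.$$
Hence
$$B_{n+1}-B_n=-y_n+O(\epsilon^2),\qquad \dot B_n=-a\,y_n+O(|a|\epsilon^2)+D_n, \tag{6.2}$$
where $D_n$ is a martingale difference of size $O(\epsilon^{3/2}\eta^{1/2})$. Any average of the $D_n$ over $O(L)$ sites with weights $O(1/L)$ is $O(\epsilon^2N^{-1/12})$.

Interpolate $B_n$ linearly in $n$, and let $\Lambda(x,s)$ be its average over $[x,x+L]$. Let $Y(x,s)$ be the average of $y_{\lfloor x'\rfloor}$ over $x'\in[x,x+L]$. The weights of these two averages differ by $O(1/L)$ at no more than four sites. Since $1/L\le\epsilon$, (6.2) gives
$$\partial_x\Lambda=-Y+O(\epsilon^2),\qquad \partial_s\Lambda=-aY+O\big(\epsilon^2(|\theta|+N^{-1/12})\big).$$
Integrate $d\Lambda$ around the triangle with vertices $(0,0)$, $(0,s)$, $(as,0)$. On the slanted side the terms $aY$ cancel. We obtain
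$$a\int_0^sY(0,s')\,ds'=a\int_0^sY(as',0)\,ds'+O\big(t(|\theta|+N^{-1/12})\big). \tag{6.3}$$

*Step 2: comparison with the linear flow.* Put $y_n^\flat=(1-r^2)|g_{n+1}(\zeta)|^2$, and define $Y^\flat$ from $y^\flat$. Then
$$J_n(\zeta,\zeta)=-a\,y_n^\flat+D_n^\flat,\qquad D_n^\flat=-2(1-r^2)\operatorname{Im}(\beta_n\bar g_{n+1}), \tag{6.4}$$
and $D^\flat_n$ obeys the same bounds as $D_n$. For the linear flow, (2.7) shows that there is a function $B^0_n(s)$ with $B^0_{n+1}-B^0_n=-y_n^\flat$ and $\dot B^0_n=J_n(\zeta,\zeta)$. So by Step 1, (6.3) also holds for $Y^\flat$ formed from $\beta^0$.

For the AL flow, Lemma 3.2 gives $y_n-y_n^\flat=O(\epsilon/\eta)$. By Lemmas 3.3(iii) and 3.4,
$$\operatorname{sd}\big(Y(x,s')-Y^\flat(x,s')\big)\le C\epsilon\,\eta^{-1}N^{-5/12}=C\epsilon N^{-13/12}$$
for every $(x,s')$. So we may replace $Y$ by $Y^\flat$ on both sides of (6.3), up to a constant and an error $C|\theta|s\epsilon N^{-13/12}$ in $L^2$. After this, the right sides of (6.3) for the two flows agree, because $\beta^0(0)=\beta(0)$.

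By (2.6) and (6.4),
$$2\operatorname{Re}\langle H(\zeta)\rangle=-aY^\flat(0,\cdot)+O(\epsilon^2N^{-1/12})+O(|\theta|\epsilon N^{-3/2}).$$
Since $\mathcal H$ has mean zero, we conclude that
$$\|\operatorname{Re}\mathcal H(\zeta)\|_2\le Ct\big(N^{-1/12}+|\theta|+|\theta|\,\epsilon^{-1}N^{-13/12}\big). \tag{6.5}$$

*Step 3: the conjugate function.* Schwarz's formula gives
$$\mathcal H(z)-\mathcal H(w)=\frac1\pi\int_{-\pi}^{\pi}\frac{\zeta(z-w)}{(\zeta-z)(\zeta-w)}\,\operatorname{Re}\mathcal H(\zeta)\,d\theta .$$
As $\eta\le N/2$, the kernel is at most $C\epsilon N/(\epsilon N+|\theta|)^2$. Its integral is bounded, and its integral against $|\theta|$ is at most $C\epsilon N\log(2/(\epsilon N))$. Insert (6.5), use $t\lambda\le T$, and apply (6.1). ∎

## 7. The Gaussian limit

Only the linear flow appears in this section. Write $\beta_n(0)=\frac1{2\pi}\int\hat\beta(\theta)e^{in\theta}d\theta$, and put
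$$\beta^\pm(s)=\frac1{2\pi}\int_{0<\pm\theta<1}\hat\beta(\theta)\,e^{is(2\cos\theta-2)}\,d\theta .$$
These are the right and left moving waves at the origin. Let $\Phi(s)$ be
$$2\int_0^s\big(|\beta^+|^2+|\beta^-|^2\big)\,ds'$$
minus its mean.

For a quadratic form $(2\pi)^{-2}\iint S(\theta,\theta')\hat\beta(\theta)\overline{\hat\beta(\theta')}$ with *symbol* $S$, the integral over $[0,s]$ along the linear flow has variance
$$\frac{\epsilon^2}{4\pi^2}\iint|S|^2\,\Gamma^2\,d\theta\,d\theta',\qquad \Gamma=\Big|\int_0^se^{2is'(\cos\theta-\cos\theta')}ds'\Big| . \tag{7.1}$$
We use the coordinates $\theta=\xi+k/2$, $\theta'=\xi-k/2$, with $|\xi|,|k|\le\pi$. Then $\Gamma\le\min(s,\,C/|k\sin\xi|)$. The symbol $S_0$ that defines $\Phi$ equals $2$ when $\theta,\theta'$ both lie in $(0,1)$ or both lie in $(-1,0)$. It vanishes elsewhere.

**7.1 Proposition.** *Fix a power of two $\kappa\ge8$. Let $I^0_{N,n}$ be $I_N^0$ translated to the site $n$, where $\epsilon n$ stays bounded. Then*
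$$\limsup_{\epsilon\to0}\Big\|\sum_{\kappa\le N\le N_*}I^0_{N,n}-\Phi(s)\Big\|_2\le C\kappa^{-1/12}.$$

PROOF. By the first identity in (2.7) and by (5.1), we may replace $\langle J\rangle$ by the single term $J_n$ in $I^0_{N,n}$, with an error $O(N^{-1/12})$. By the second identity, we may then replace $\operatorname{Im}J_n$ by $\operatorname{Im}(j_n(z)-j_n(w))$, with an error $O(1/N)$. The sum over $N$ telescopes. So it suffices to show that
$$\operatorname{sd}\Big(\int_0^s\operatorname{Im}j_n(1-\delta)\,ds'-\Phi(s)\Big)\to0,\qquad\delta=\kappa\epsilon .$$
Let $p(\theta)=(1-\delta)e^{i\theta}/(1-(1-\delta)e^{i\theta})$. From the definition of $j_n$, the symbol of $\operatorname{Im}j_n(1-\delta)$ is
$$S=-i\,e^{i(n-1/2)k}\sin\xi\,\big(p(\theta)-\overline{p(\theta')}\big).$$
We estimate (7.1) for $S-S_0$ in three regions.

If $|k|\ge|\xi|$, then $|S|\Gamma\le C(|p(\theta)|+|p(\theta')|)\min(s|k|,1/|k|)$. Since $\int|p|^2\le C/\delta$, the contribution of $S$ is at most $C\epsilon^2s^{1/2}/\delta\le Ct^{1/2}$. On the support of $S_0$ we have $|k|\le2|\xi|\le 2$, so $S_0$ contributes at most $C\epsilon^2\int\min(s,k^{-2})^2|k|\,dk\le Ct$.

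If $|k|<|\xi|$ and $|\xi|\ge1/2$, then $|S|+|S_0|\le C|\sin\xi|$ and $\int\Gamma^2dk\le Cs/|\sin\xi|$. The contribution is at most $Ct$.

If $|k|<|\xi|<1/2$, then $S_0=2$. Here $|p(\theta)|\le C/|\xi|$ and $p(\theta)=i/\theta+O(1+\delta/\xi^2)$, and similarly for $\theta'$. Hence
$$|S-S_0|\le C\big(|\xi|+\min(1,\delta/|\xi|)+|k/\xi|+\min(1,|nk|)\big).$$
We have the following bounds, with the integrals taken over $|k|<|\xi|$:
$$\int\Gamma^2dk\le C\min\Big(s^2|\xi|,\frac s{|\xi|}\Big),\qquad \int\frac{k^2}{\xi^2}\,\Gamma^2dk\le C\min\big(s^2|\xi|,|\xi|^{-3}\big),$$
$$\int\min(1,|nk|)^2\,\Gamma^2dk\le C\min\Big(s^2|\xi|,\frac{|n|}{\xi^2}\Big).$$
Since $\delta\le s^{-1/2}$ for small $\epsilon$, the contribution is at most $C(t+|\epsilon nt|^{2/3})$. All three contributions tend to zero. ∎

**7.2 Proposition.** *The pair $\big(q_\epsilon(0),\ \Phi(\tau/(\lambda\epsilon^2))_{\tau\ge0}\big)$ converges in finite dimensional distributions to $(W,\sqrt{2/\pi}\,B)$, where $B$ is a standard Brownian motion independent of $W$. Moreover $\operatorname{Var}\Phi(s)=\frac2\pi t\lambda+o(1)$.*

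PROOF. Apply (7.1) to $S_0$, with $s\ge4$; for $s<4$ the variance is $O(\epsilon^2)$. The regions $|\xi|<s^{-1/2}$ and $|\xi|>1/2$ contribute $O(t)$. For the remaining $\xi$, change variables to $y=4\sin\xi\sin(k/2)$ and use $\int_{\mathbb R}|e^{isy}-1|^2y^{-2}dy=2\pi s$. This gives
$$\int_{|k|<2|\xi|}\Gamma^2\,dk=\frac{\pi s}{|\xi|}+O(s+|\xi|^{-3}).$$
Hence $\operatorname{Var}\Phi(s)=\frac t\pi\log s+O(t)=\frac2\pi t\lambda+o(1)$. The increments of $\Phi$ are stationary, so the covariances converge to those of $\sqrt{2/\pi}\,B$.

Next we bound the operator norm of the form. Split $\beta^\pm$ at $|\theta|=s^{-1/2}$. Use the Cauchy–Schwarz inequality on the lower part, and Plancherel's theorem in time on the upper part. For square summable data this gives
$$\int_0^s|\beta^\pm|^2\,ds'\le Cs^{1/2}\sum_n|\beta_n(0)|^2 .$$
Therefore any fixed real linear combination of values of $\Phi$ can be written as $\sum_l\mu_l(|\gamma_l|^2-1)$. Here the $\gamma_l$ are independent standard complex Gaussians, $\sum\mu_l^2$ converges, and $\max|\mu_l|\le C\lambda^{-1/2}\to0$. Such a sum is asymptotically normal.

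Restricting the form to the orthogonal complement of a fixed number of linear functionals changes it by $O(\lambda^{-1/2})$ in $L^2$. So it is asymptotically independent of those functionals. Finally, $\sum_n\varphi(\epsilon n)(\alpha_n-\beta_n)=O(\epsilon)$ for every test function $\varphi$. ∎

## 8. The continuum limit

We now put the pieces together. Write $q(\varphi)$ for the pairing of $q$ with a test function. With $\nu_N$ as in Proposition 5.1, define
$$\omega_\epsilon=\frac2{\epsilon^2}\sum_{8\le N\le N_*}\nu_N=\frac{2\sigma}\epsilon+O(\lambda),\qquad \Theta_\epsilon(\tau)=-2\sigma\,\Phi\big(\tau/(\lambda\epsilon^2)\big).$$

**8.1 Theorem.** *Let $\sigma=\pm1$, and for each $\epsilon$ take an equilibrium solution of (1.2). For every $\varphi\in C_c^\infty(\mathbb R)$ and every $T>0$,*
$$\lim_{\epsilon\to0}\ \sup_{0\le\tau\le T}E\Big|e^{i\omega_\epsilon\tau/\lambda}q_\epsilon(\tau/\lambda)(\varphi)-e^{i\Theta_\epsilon(\tau)}q_\epsilon(0)(\varphi)\Big|^2=0 .$$
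*The process $e^{i\omega_\epsilon\tau/\lambda}q_\epsilon(\tau/\lambda)$, $\tau\ge0$, converges in finite dimensional distributions to $e^{i\sqrt{8/\pi}\,B(\tau)}W$, where $B$ is a standard Brownian motion independent of $W$. Uniformly for $0\le\tau\le T$,*
$$e^{i\omega_\epsilon\tau/\lambda}\,E\Big[q_\epsilon(\tau/\lambda)(\varphi)\,\overline{q_\epsilon(0)(\varphi)}\Big]\longrightarrow e^{-4\tau/\pi}\|\varphi\|_{L^2}^2 . \tag{8.1}$$

PROOF. Let $\tau\in[0,T]$ depend arbitrarily on $\epsilon$, and put $t=\tau/\lambda$. Let $n$ be a site with $\epsilon n$ bounded. Fix $\kappa\ge2$ and a power of two $\kappa'\ge8$, and set $z=1-\kappa\epsilon$, $w=1-\kappa'\epsilon$. Normalize both Weyl solutions at $n$ at time $0$.

The product of the $P_N$ over $\kappa'\le N\le N_*$, translated to $n$, is $\hat v_n(w)$. Sum Propositions 5.1 and 6.1 over these $N$, and apply Proposition 7.1. The omitted terms $\nu_Ns$ with $N<\kappa'$ are $O(\kappa't)$. We get
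$$\limsup_{\epsilon\to0}E\big|\hat v_n(w)(s)-e^{i(\omega_\epsilon t/2+\sigma\Phi(s))}\big|\le C\kappa'^{-1/12}. \tag{8.2}$$

Consider the event that $X_n(z),X_n(w)\le1/2$ at time $0$. By Lemma 3.2, its complement has probability at most $C(\kappa^{-4}+\kappa'^{-4})$. On this event, Proposition 4.1 gives $\hat v_n(z)(s)-\hat v_n(w)(s)\to0$ in probability. Also
$$F_n=\frac{u_nv_n}{K_n}\,\overline{\hat v_n}^{\,2},$$
and by Proposition 4.1 the increment of the first factor tends to zero in probability. The moments of $F_n$ are bounded. Combining these facts with (8.2) and letting $\kappa'\to\infty$, we obtain
$$\limsup_{\epsilon\to0}E\big|e^{i\omega_\epsilon t}F_n(z)(s)-e^{i\Theta_\epsilon(\tau)}F_n(z)(0)\big|\le C\kappa^{-2}. \tag{8.3}$$
Since $n$ was arbitrary, this holds uniformly for $\epsilon n$ in a bounded set.

To recover the field, put $\tilde\varphi_n=\epsilon^{-1}(\varphi(\epsilon n)-z\varphi(\epsilon n-\epsilon))$. Then $|\tilde\varphi_n|\le C\kappa$. Since $\beta_n=g_n-zg_{n+1}$, Lemma 3.2 gives, at each time,
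$$q_\epsilon(\varphi)=\epsilon\sum_n\tilde\varphi_ng_n+O(\epsilon)=\epsilon\sum_n\tilde\varphi_nF_n+O(\kappa^{-1/2}).$$
With (8.3), the difference in the theorem has $L^1$ norm at most $C\kappa^{-1/2}+o(1)$. Let $\kappa\to\infty$. Fourth moments are bounded, so the convergence holds in $L^2$.

The other two statements follow from Proposition 7.2 and $Ee^{i\sqrt{8/\pi}B(\tau)}=e^{-4\tau/\pi}$. Its variance formula gives the uniformity in $\tau$. ∎

**8.2 Corollary.** *Let $\sigma=\pm1$, and let $\theta_\epsilon:\mathbb R\to\mathbb R$ be arbitrary deterministic measurable functions.*

*(i) For every $\varphi\in C_c^\infty(\mathbb R^2)$,*
$$\lim_{\epsilon\to0}E\Big|\int e^{i\theta_\epsilon(t)}q_\epsilon(t)(\varphi(t,\cdot))\,dt\Big|^2=0 .$$

*(ii) For $0\ne\varphi\in C_c^\infty(\mathbb R)$, the processes $t\mapsto e^{i\theta_\epsilon(t)}q_\epsilon(t)(\varphi)$ do not converge in law in $L^1(0,1)$, or in $C[0,1]$, along any sequence $\epsilon\to0$.*

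PROOF. (i) Divide the time support of $\varphi$ into intervals of length $T/\lambda$. On each interval we may freeze the time variable of $\varphi$, with an error $O(T/\lambda)$. A time translate of an equilibrium solution is again an equilibrium solution, so (8.1) applies at every base time. Its convergence is uniform over the functions $\varphi(t,\cdot)$, which form a compact set.

Hence the average of the integrand over one interval has second moment at most
$$\frac C{T^2}\int_0^T\!\!\int_0^Te^{-4|\tau-\tau'|/\pi}\,d\tau\,d\tau'+o(1)\le\frac CT+o(1).$$
This bound does not depend on $\theta_\epsilon$. Apply Minkowski's inequality, let $\epsilon\to0$, and then let $T\to\infty$.

(ii) By (i), any limit in law is the zero process. But the $L^1(0,1)$ norms of these processes are bounded in $L^2$ of the probability space, and their expectations tend to $E|W(\varphi)|>0$. This is a contradiction. ∎
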